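\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{Fixed price one is not a measure equivalence invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct two finitely generated lattices in the automorphism group of a small cancellation complex. One has fixed price one, while the Bernoulli action of the other has cost greater than one. Hence fixed price one is not preserved by measure equivalence, and the maximal cost does not scale with the index of a coupling. This answers negatively a question from Furman's survey of measured group theory. It also follows that fixed price one does not pass from a lattice to the ambient locally compact group. The complex comes from a Rips construction which is equivariant under the automorphism groups of two trees.
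\end{abstract}

\section{Introduction}\label{sec:intro}

The {\bf cost} of an essentially free, probability measure preserving (pmp) action of a countable group $\Gamma$ on $(\Omega,\mu)$ is defined as follows. Assign to every $\omega\in\Omega$, measurably and equivariantly, a connected graph with vertex set $\Gamma$. Then minimize half the expected degree of a vertex over all such assignments. We write $C_*(\Gamma)$ and $C^*(\Gamma)$ for the infimum and the supremum of the cost over all essentially free pmp actions. The group has {\bf fixed price} if $C_*(\Gamma)=C^*(\Gamma)$, and {\bf fixed price one} if both equal $1$, the smallest possible value for an infinite group.

Cost was introduced by Levitt~\cite{Lev95} and developed by Gaboriau~\cite{Gab00}, who asked whether every group has fixed price. Ab\'ert and Weiss~\cite{AW13} showed that for finitely generated $\Gamma$ the value $C^*(\Gamma)$ is attained by the {\bf Bernoulli action} on $[0,1]^\Gamma$. Fixed price one has recently been proved for lattices in higher rank semisimple Lie groups~\cite{FMW23} and for products of infinite groups~\cite{Khe25}; see also~\cite{Mel23,BB25,Slu26}. In the other direction, a group without fixed price was announced in~\cite{OAI26}.

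Two countable groups are {\bf measure equivalent} if they have commuting, free, measure preserving actions on a $\sigma$-finite measure space, each with a fundamental domain of finite positive measure. The basic example is a pair of lattices in one locally compact second countable (lcsc) group. For measure equivalent groups $\Gamma$ and $\Lambda$, Gaboriau's induction formula gives
$$
C_*(\Lambda)-1=c\,\big(C_*(\Gamma)-1\big),
$$
where $c\in(0,\infty)$ is the ratio of the measures of the fundamental domains. Furman pointed out that the corresponding statement for $C^*$ is unknown.

\begin{question}[{\cite[Section~3.1.2]{Fur11}}]\label{qu:Furman}
Does the same proportionality hold for $C^*$? In particular, is fixed price one invariant under measure equivalence?
\end{question}

A positive answer would have had strong consequences. For instance, fixed price one for the uniform lattices of $\mathrm{SL}_3(\mathbb R)$, first proved in~\cite{FMW23}, would follow at once from the much older case of $\mathrm{SL}_3(\mathbb Z)$ in~\cite{Gab00}. We show that the answer is negative.

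\begin{theorem}\label{thm:mainME}
There are measure equivalent, finitely generated, infinite groups $\Gamma$ and $\Lambda$ with $C^*(\Lambda)=1<C^*(\Gamma)$.
\end{theorem}

Cost is also defined for actions of unimodular lcsc groups~\cite{Car23,AM22}. If such a group has fixed price, then so do all of its lattices, see~\cite[Section~1]{Mel23}. Our second result shows that a single lattice does not suffice for the converse.

\begin{theorem}\label{thm:mainLC}
There is a unimodular lcsc group which does not have fixed price, but contains a finitely generated lattice with fixed price one.
\end{theorem}

\subsection{Two lattices on one complex}

Both results are consequences of the following more precise statement.

\begin{theorem}[\textsc{Lattices with different maximal cost}]\label{thm:mainComplex}
There is a locally finite, simply connected polygonal complex $X$ such that $\aut(X)$ contains
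\begin{itemize}
\item[{\rm(i)}] a finitely generated non-uniform lattice $\Lambda$ with fixed price one, and
\item[{\rm(ii)}] a torsion-free hyperbolic uniform lattice $\Gamma$ whose Bernoulli action has cost greater than one.
\end{itemize}
\end{theorem}

The complex is a geometric form of the Rips construction~\cite{Rip82}. We add loops to the product $T\times T$ of two $4$-regular trees and attach long cells satisfying a small cancellation condition. Any seven consecutive edges of a cell determine the square of $T\times T$ over which the cell lies. This makes small cancellation compatible with invariance under the non-discrete group $\aut(T)\times\aut(T)$, so that lattices of this group lift to the universal cover $X$. We obtain $\Gamma$ from a product of two free groups and $\Lambda$ from a projective linear group over $\mathbb F_3[t,t^{-1}]$.

The cells let a path avoid any one vertex of a square. We apply this in two directions. Pushing paths away from the cusps of $\Lambda$ shows that $\Lambda$ is finitely generated. Pushing paths into the cusps shows that any two components of the thin part come within bounded distance of each other infinitely often. Since the thin part has arbitrarily small covolume, fixed price one follows.

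The Bernoulli action of $\Gamma$ has no substitute for the thin part, because the cells in a sparse factor of iid family overlap very little. Starting from a hypothetical graph of cost close to one, we simplify it by folding edges, completing cells and deleting arcs. The bound on overlaps keeps the completed cells sparse. In the end they would nevertheless fill almost all relevant cycles, and a dimension count rules this out.

\subsection{Remarks on earlier work}

The closest earlier result is~\cite{OAI26}, where an amalgam of a free group with a direct product is shown to have two actions of different costs. Question~\ref{qu:Furman} requires a second, measure equivalent group all of whose actions are cheap. We do not use~\cite{OAI26}, and we prove the lower bound that we need directly.

Joining, at negligible cost, components which approach each other infinitely often goes back to~\cite{Gab00} and is central to~\cite{FMW23,Khe25}. Sparse connected subgraphs were used to prove cost one in~\cite{HP20}. Our lower bound combines Stallings folds~\cite{Sta83}, whose measured version appears in~\cite{Gab00}, with moves in the style of Arzhantseva and Ol'shanskii~\cite{AO96}. Its potential is modeled on the perimeter of McCammond and Wise~\cite{MW05}. The bound on overlaps comes from the entropy inequality of Cs\'oka, Harangi and Vir\'ag~\cite{CHV20}, applied to the walls of Wise~\cite{Wis04}.

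\medskip
{\noindent\bf Notation.} We write $V(Y)$ and $E(Y)$ for the vertices and the unoriented edges of a graph or complex $Y$. A {\bf cell} is a $2$-cell. A walk is {\bf reduced} if no edge is immediately followed by its reverse. Homotopies of walks fix the endpoints. Chains are finitely supported and have real coefficients, and we identify a walk or an oriented cycle with its $1$-chain when convenient. If $A$ is a family of cells or cycles, $E(A)$ is the set of edges lying on at least one member of $A$. Finally, $T$ is the $4$-regular tree, and two vertices of $T\times T$ are adjacent if they agree in one coordinate and are adjacent in the other.

\section{A Rips construction over a product of trees}\label{sec:complex}

This section defines $X$, $\Gamma$ and $\Lambda$ and collects their basic properties.

\subsection{Description of the complex}

Set $m\coloneqq160000$. At every vertex of $T\times T$, attach $m$ oriented loops labeled by the elements of $\mathbb Z/m\mathbb Z$. For $0\le j\le399$, let $a_j\coloneqq j(j+1)/2$ and define labels
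$$
s_{i,j}\coloneqq i+a_j\quad(i\in\mathbb Z/m\mathbb Z),\qquad s_{*,j}\coloneqq-a_j .
$$
We read the index $j$ modulo $400$. For $i\ne*$, the differences $s_{i,j+1}-s_{i,j}$ are $1,2,\ldots,399,-79800$, and for $i=*$ they are the negatives of these. These $800$ numbers are distinct modulo $m$. Therefore
\begin{equation}\label{equ:labels}
\text{the pair }(s_{i,j},s_{i,j+1})\text{ determines both }i\text{ and }j.
\end{equation}

A {\bf corner} is a quadruple $\kappa=(v,v_1,v_2,w)$ of vertices of the form
$$
v=(x,y),\quad v_1=(x',y),\quad v_2=(x,y'),\quad w=(x',y'),
$$
where $x'$ is adjacent to $x$ and $y'$ to $y$. Each vertex $v$ is the first entry of $16$ corners. Given $\kappa$, let $u_0\coloneqq v$ and let
$$
(u_1,\ldots,u_{399})\coloneqq(v_2,w,v_1,w,v_2,w,v_1,\ldots,w,v_1).
$$
For each $i\in\mathbb Z/m\mathbb Z$, attach a cell $(\kappa,i)$ along the following closed walk: for $j=0,\ldots,399$, traverse the loop $s_{i,j}$ at $u_j$ in the positive direction and then step to $u_{j+1}$. Attach one more cell $(\kappa,*)$ in the same way, except that the loop $s_{*,0}$ is traversed at $u_1$, just before $s_{*,1}$, instead of at $u_0$. Every boundary walk is cyclically reduced and has length $800$.

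Let $Z$ be the resulting complex, let $X$ be its universal cover and let $N$ be the group of deck transformations. The cells were designed for the next lemma.

\begin{lemma}[\textsc{Detours}]\label{lm:detour}
Let $(v,v_1,v_2,w)$ be a corner. Consider a walk in $Z$ which steps from $v_1$ or $v_2$ to $v$, traverses some loops at $v$, and then steps to $v_1$ or $v_2$. It is homotopic to a walk which visits only $v_1$, $v_2$ and $w$.
\end{lemma}

\begin{proof}
Let $e_1$ be the step from $v_1$ to $v$, let $e_2$ be the step from $v$ to $v_2$, and let $\ell_i$ be the loops at $v$. After inserting backtracks, the walk is a concatenation of the walks $e_1e_2$ and $e_1\ell_ie_2$ and their reverses. These are parts of the boundaries of $(\kappa,*)$ and $(\kappa,i)$. The remaining parts visit only $v_1$, $v_2$ and $w$.
\end{proof}

\subsection{The uniform lattice}

The group $\aut(T)\times\aut(T)$ acts faithfully on $Z$, preserving the labels and orientations of the loops. The {\bf lift} of a subgroup is the group of all automorphisms of $X$ which cover one of its elements. It is an extension of that subgroup by $N$.

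View $T$ as the Cayley graph of the free group $F_2$, and let $\Gamma$ be the lift of $F_2\times F_2$. Then $\Gamma$ acts freely on $X$ with one orbit of vertices, $m+4$ orbits of edges and $16(m+1)$ orbits of cells. Thus $X$ is the Cayley complex of a finite presentation of $\Gamma$. Moreover, $\Gamma$ is a uniform lattice in the lcsc group $\aut(X)$, which is therefore unimodular.

\begin{proposition}[\textsc{Small cancellation}]\label{prop:SC}
The group $\Gamma$ is torsion-free and hyperbolic, $N$ is infinite, and the following hold in $X$:
\begin{itemize}
\item[{\rm(i)}] Every reduced closed walk of positive length has a subwalk of length $780$ which runs along the boundary of a cell.
\item[{\rm(ii)}] The boundary of every cell is an embedded cycle, and a reduced walk of length $7$ lies on at most one cell.
\item[{\rm(iii)}] Every finite set $A$ of cells satisfies $|E(A)|\ge400|A|$, and the boundary map is injective on $2$-chains.
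\end{itemize}
\end{proposition}

\begin{proof}
We first show that a walk of length $7$ in $Z$ occurs at most once in the cyclic boundary walks of the cells and their reverses. Such an occurrence contains at least three loops and at least three edges of $T\times T$. The direction of the loops determines the orientation. By~\eqref{equ:labels}, two successive loops determine $i$ and the position in the boundary walk. Any four cyclically consecutive vertices $u_j$ include $v_1$ and $v_2$, at positions which are now known, and these two vertices determine $\kappa$.

Hence all pieces of the presentation of $\Gamma$ have length at most $6$, and no relator is a proper power. The presentation satisfies $C'(\lambda)$ for $\lambda=7/800<1/6$, so $\Gamma$ is torsion-free and hyperbolic. If $N$ were finite, $\Gamma/N\cong F_2\times F_2$ would be hyperbolic, which is false.

(i). This is Greendlinger's lemma~\cite[Theorem~V.4.4]{LS77}: under $C'(\lambda)$ with $\lambda\le1/6$, a non-empty reduced word representing the identity contains more than the fraction $1-3\lambda$ of a cyclic conjugate of a relator or its inverse. In particular, the $1$-skeleton of $X$ is a simple graph.

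(ii). A boundary walk which is not embedded would contain a reduced closed walk of length between $1$ and $400$, contradicting (i). The second assertion was shown above.

(iii). Form an auxiliary multigraph on the set $E(X)$ with one link for each pair of opposite edges in each cell. It is a forest~\cite{Wis04}; here is a direct proof. A cycle in it gives cyclic sequences of edges $e_j$ and cells $\sigma_j$ such that $e_j,e_{j+1}$ are opposite in $\sigma_j$ and $\sigma_j\ne\sigma_{j+1}$. Choose an endpoint of each $e_j$, and join consecutive chosen points by shortest arcs in $\partial\sigma_j$. These arcs have length $399$ or $400$. By (ii), at most $6$ edges of each arc cancel at each junction. We obtain a reduced closed walk made of arcs with lengths in $[387,400]$. The subwalk given by (i) shares at least $7$ edges with each of two consecutive arcs. By (ii), this forces $\sigma_j=\sigma_{j+1}$ for some $j$, a contradiction.

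The cells of $A$ thus give a forest with $400|A|$ links on the set $E(A)$, which proves the inequality. If $A\neq\emptyset$, a leaf of this forest is an edge lying on exactly one cell of $A$. Applying this to the support of a $2$-chain gives injectivity.
\end{proof}

\subsection{The non-uniform lattice}

Let $\Delta$ be the quotient of $\mathrm{GL}_2(\mathbb F_3[t,t^{-1}])$ by its center. It acts faithfully on the product of the Bruhat--Tits trees over $\mathbb F_3((t))$ and $\mathbb F_3((t^{-1}))$, which we identify with $T\times T$. A vertex $v$ of this product determines a rank two vector bundle on the projective line, up to twisting by a line bundle. This bundle is a twist of $\mathcal O\oplus\mathcal O(n)$ for a unique $n\ge0$, and we call $h(v)\coloneqq n$ the {\bf height} of $v$. We use the following classical facts; see~\cite[Chapter~II, \S2]{Ser80} and~\cite{RT94}, where $h$ is called the codistance.
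\begin{itemize}
\item[(H1)] The $\Delta$-orbits of vertices are the level sets of $h$. The stabilizer of a vertex of height $n$ has order $24$ if $n=0$ and $2\cdot3^{n+1}$ if $n\ge1$.
\item[(H2)] The heights of adjacent vertices differ by exactly one. A vertex of positive height has exactly one higher neighbor in each of the two coordinates.
\end{itemize}

Let $\Lambda$ be the lift of $\Delta$, and pull $h$ back to $X$. Then (H1) also describes the action of $\Lambda$ on $V(X)$. In particular, $\Lambda$ is discrete and not cocompact in $\aut(X)$. Normalize Haar measure so that vertex stabilizers in $\aut(X)$ have measure one. The covolume of $\Lambda$ is then
$$
\sum_{x\in\Lambda\backslash V(X)}\frac1{|\Lambda_x|}=\frac1{24}+\sum_{n\ge1}\frac1{2\cdot3^{n+1}}=\frac18 .
$$
Thus $\Lambda$ is a non-uniform lattice in $\aut(X)$.

\section{Fixed price one for the non-uniform lattice}\label{sec:Lambda}

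The goal of this section is the following result.

\begin{theorem}\label{thm:Lambda}
The group $\Lambda$ is finitely generated and has fixed price one.
\end{theorem}

\subsection{The thick and the thin part}

Let $X_{\le n}$ and $X_{\ge n}$ be the subgraphs of $X$ induced by the vertices of height at most $n$ and at least $n$. If $h(x,y)\ge1$, let $y^+(x,y)$ be the neighbor of $y$ which increases the height. We claim that
\begin{equation}\label{equ:up}
y^+(x,y)=y^+(x',y)\quad\text{if $x,x'$ are adjacent and }h(x,y),h(x',y)\ge1 .
\end{equation}
Indeed, suppose that $h(x,y)=h(x',y)+1$ and put $y^+\coloneqq y^+(x,y)$. Then $h(x',y^+)\ge h(x,y^+)-1=h(x',y)+1$.

\begin{proposition}[\textsc{Connectivity}]\label{prop:connectivity}
The following hold:
\begin{itemize}
\item[{\rm(i)}] The graph $X_{\le1}$ is connected.
\item[{\rm(ii)}] For $n\ge1$, every component of $X_{\ge n}$ is $N$-invariant.
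\end{itemize}
\end{proposition}

\begin{proof}
(i). Since homotopies lift to $X$, it suffices to show that a walk in $Z$ whose endpoints have height at most $1$ is homotopic to a walk of maximal height at most $1$. Suppose that the maximal height is $n\ge2$. Each visit to a vertex $v$ of height $n$ arrives from a lower neighbor, traverses some loops, and leaves to a lower neighbor. If both steps change the same coordinate, insert a backtrack to a lower neighbor in the other coordinate. Now every such visit is of the form in Lemma~\ref{lm:detour}, for a corner with $h(v_1)=h(v_2)=n-1$. By~\eqref{equ:up}, we have $h(w)=n-2$. Replacing all of these visits by detours lowers the maximal height, and we iterate.

(ii). Let $v=(x_0,y_0)$ have positive height. We must show that every closed walk in $Z$ based at $v$ is homotopic to one on which $h\ge h(v)$. Follow the higher neighbors in each coordinate to get rays $(x_i)$ and $(y_j)$ in $T$. By~\eqref{equ:up} and induction on $j$, we have $h(x_i,y_j)=h(v)+i+j$ for all $i,j\ge0$. Define
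$$
\beta(x,y)\coloneqq h(v)+\lim_{i\to\infty}\big(i-\dist(x,x_i)\big)+\lim_{j\to\infty}\big(j-\dist(y,y_j)\big).
$$
Then $\beta(v)=h(v)$, and $h\ge\beta$ everywhere because $h$ is $1$-Lipschitz. The function $\beta$ changes by $\pm1$ along edges of $T\times T$. Every vertex $u$ has exactly two neighbors with larger $\beta$, one in each coordinate, and the fourth vertex of the resulting corner has value $\beta(u)+2$.

If the minimum of $\beta$ along the walk is less than $\beta(v)$, then Lemma~\ref{lm:detour} applies to every visit to a minimizing vertex, and the detours raise the minimum. After finitely many repetitions, $h\ge\beta\ge h(v)$ along the walk.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Lambda}}

We use Gaboriau's induction formula~\cite[Proposition~II.6]{Gab00}. It states that for a measure preserving countable equivalence relation on a finite measure space, the cost minus the total measure is unchanged by restriction to a subset meeting almost every class.

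\begin{proof}[Proof of Theorem~\ref{thm:Lambda}]
The group $\Lambda$ acts on the connected, locally finite graph $X_{\le1}$ with finite stabilizers and two orbits of vertices. Hence it is finitely generated.

Fix an essentially free pmp action of $\Lambda$ on $(\Omega,\mu)$, as well as $n\ge1$ and $\eps>0$. Let $W\coloneqq V(X_{\ge n})$ and enumerate $W\times W$ as $(x_j,y_j)_{j\ge1}$. Since $N$ is infinite, the marker lemma~\cite[Lemma~6.7]{KM04} gives sets $A_j\subset\Omega$ which meet almost every $N$-orbit and satisfy $\mu(A_j)\le\eps2^{-j}$. Let $\Phi(\omega)$ be the graph obtained from $X_{\ge n}$ by adding an edge between $gx_j$ and $gy_j$ whenever $g\in\Lambda$ and $g^{-1}\omega\in A_j$. This assignment is equivariant.

Almost surely, for every $j$ there is $g\in N$ with $g^{-1}\omega\in A_j$. By Proposition~\ref{prop:connectivity}~(ii), $x_j$ is connected to $gx_j$ and $y_j$ to $gy_j$ within $X_{\ge n}$. Thus $\Phi(\omega)$ is almost surely connected.

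Consider the quotient of $(W\sqcup\Lambda)\times\Omega$ by the diagonal action of $\Lambda$, with the quotient measure. Declare two points equivalent if they have representatives with the same $\Omega$-coordinate. This relation preserves the measure. The part coming from $\Lambda\times\Omega$ has measure one and carries the orbit relation of our action. The part coming from $W\times\Omega$ has measure
$$
\theta_n\coloneqq\sum_{k\ge n}\frac1{2\cdot3^{k+1}},
$$
and $\Phi$ generates the restriction of the relation to it. Since $X$ has degree $2m+8$, the edges of $X_{\ge n}$ contribute at most $(m+4)\theta_n$ to the cost. The edges with index $j$ contribute at most $\mu(A_j)$. Both parts meet every class, so the induction formula bounds the cost of the action by
$$
1+(m+4)\theta_n+\eps .
$$
Letting $n\to\infty$ and $\eps\to0$ completes the proof.
\end{proof}

\section{The Bernoulli action of the uniform lattice}\label{sec:Gamma}

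In this section we prove the complementary lower bound.

\begin{theorem}\label{thm:Gamma}
The Bernoulli action of $\Gamma$ has cost greater than one.
\end{theorem}

\subsection{Factor of iid families}

Identify $V(X)$ with $\Gamma$ and let $\omega=(\omega_g)_{g\in\Gamma}$ be iid ${\rm Unif}[0,1]$ labels. An {\bf FIID family} is a subset $A(\omega)\subset\Gamma\times\mathbb N$ depending measurably and equivariantly on $\omega$. Its {\bf intensity} is
$$
\iota(A)\coloneqq\mathbb E\,\big|A\cap(\{1\}\times\mathbb N)\big|.
$$
Any countable free $\Gamma$-set embeds in $\Gamma\times\mathbb N$, so we may speak of FIID families of vertices, edges, cells or walks, and of FIID graphs and maps. The families of all vertices, edges and cells of $X$ have intensities $1$, $m+4$ and $16(m+1)$. By the Mass Transport Principle, intensities obey the usual rules of double counting. All choices below are made measurably and equivariantly, which is possible because the labels are almost surely distinct.

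We need two known facts. Their short proofs are given in Appendix~\ref{app:proofs}. The first is a basic property of von Neumann dimension.

\begin{lemma}[\textsc{Spanning families}]\label{lm:dimension}
Let $A$ and $J$ be FIID families, and let $(z_j)_{j\in J}$ be an FIID assignment of finitely supported real functions on $A$. If these almost surely span all finitely supported functions on $A$, then $\iota(A)\le\iota(J)$.
\end{lemma}

The second is the entropy inequality of~\cite{CHV20}, with the expansion constant supplied by Proposition~\ref{prop:SC}~(iii). We write $H$ for Shannon entropy.

\begin{lemma}[\textsc{Entropy inequality}]\label{lm:entropy}
Let $A$ be an FIID family of cells of $X$. Put $\xi_\sigma\coloneqq\mathbf 1\{\sigma\in A\}$ for a cell $\sigma$ and $\xi_e\coloneqq(\xi_\sigma)_{\sigma\ni e}$ for an edge $e$. Then
$$
\sum_eH(\xi_e)\ge400\sum_\sigma H(\xi_\sigma),
$$
where the sums run over representatives of the $\Gamma$-orbits.
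\end{lemma}

\subsection{Sparse families of cells}

Let $\varphi$ be a graph morphism from a graph $Y$ to the $1$-skeleton of $X$. We call $\varphi$ an {\bf immersion} if it is injective on the edges at each vertex. A {\bf cycle over} a cell $\sigma$ is a cycle of $Y$ which $\varphi$ maps isomorphically onto $\partial\sigma$. For an immersion, uniqueness of lifts gives the following observation.
\begin{itemize}
\item[($\star$)] If a walk in $Y$ is mapped into $\partial\sigma$ and meets a cycle over $\sigma$, then it is contained in that cycle. In particular, distinct cycles over $\sigma$ are disjoint.
\end{itemize}

Let $Q$ be the maximal number of cells containing an edge of $X$, and set
$$
K\coloneqq\log\big((m+4)Q\big)+Q+1,\qquad\delta\coloneqq\exp(-K).
$$
The next proposition is the only place where we use more about the Bernoulli action than its freeness.

\begin{proposition}[\textsc{Small overlaps}]\label{prop:overlap}
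Let $Y\to X$ be an FIID immersion, and let $\mathcal A$ be an FIID family of distinct cycles of $Y$ over cells. If $\iota(\mathcal A)\le\delta$, then $\iota(E(\mathcal A))\ge200\,\iota(\mathcal A)$.
\end{proposition}

\begin{proof}
First let $A$ be an FIID family of cells of $X$, with $0<a\coloneqq\iota(A)\le\delta$. Put $b\coloneqq\iota(E(A))$ and $b_e\coloneqq\mathbb P(e\in E(A))$. Double counting gives $b\ge a/Q$. Each cell belongs to $A$ with probability at most $a$, so
$$
\sum_\sigma H(\xi_\sigma)\ge a\log(1/a).
$$
The variable $\xi_e$ is non-zero with probability $b_e$ and takes at most $2^Q$ values. Hence $H(\xi_e)\le b_e(\log(1/b_e)+1+Q)$. There are $m+4$ orbits of edges, so by concavity
$$
\sum_eH(\xi_e)\le b\Big(\log\frac{m+4}b+1+Q\Big)\le b\big(\log(1/a)+K\big)\le2b\log(1/a).
$$
Lemma~\ref{lm:entropy} now yields $b\ge200a$.

For the general case, let $A_j$ be the family of cells with at least $j$ cycles of $\mathcal A$ over them. Then $\sum_{j\ge1}\iota(A_j)=\iota(\mathcal A)\le\delta$. By ($\star$), each edge of $E(A_j)$ has at least $j$ preimages in $E(\mathcal A)$. Therefore
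$$
\iota(E(\mathcal A))\ge\sum_{j\ge1}\iota(E(A_j))\ge200\,\iota(\mathcal A). \qedhere
$$
\end{proof}

\subsection{Models and folding}

Put $\eps\coloneqq\delta/4$. For the rest of Section~\ref{sec:Gamma}, we assume for a contradiction that the Bernoulli action has cost less than $1+\eps$.

There is then a connected FIID graph $\Phi$ on $V(X)$ with $\iota(E(\Phi))\le1+\eps$ whose edges have bounded length in $X$. To see this, start from a connected FIID graph of edge intensity less than $1+\eps$ and keep only its edges of length at most $R$. Add every edge of $X$ whose endpoints are no longer connected. The intensity of the added edges tends to zero as $R\to\infty$.

Let $B\coloneqq\{x\in V(X):\omega_x\le\eps\}$, so that $\iota(B)=\eps$. For every $x\notin B$, choose an edge of $\Phi$ which leads from $x$ closer to $B$ in $\Phi$. The chosen edges form a spanning forest of edge intensity $1-\eps$. The tree of $x$ contains exactly one vertex $\rho(x)$ of $B$.

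Let $Y_0$ be obtained from $\Phi$ by replacing each edge with its own copy of a geodesic of $X$ between the endpoints. It comes with a graph morphism to $X$. For an edge $e=[x,x']$ of $X$, let $n_e$ be the distance in $Y_0$ between $\rho(x)$ and $\rho(x')$. The objects $B$, $\rho$ and $(n_e)$ are fixed from now on.

Given a graph morphism $Y\to X$, a {\bf syllable} is a walk in $Y$ of length less than $800$ whose image lies in the boundary of one cell. Every single edge is a syllable.

\begin{definition}
A {\bf premodel} consists of the following FIID objects: a connected graph $Y\supset B$ with finite edge intensity, a graph morphism $\varphi\colon Y\to X$ which is the identity on $B$, and a family $\cC$ of cycles over cells, called {\bf marked}. We require:
\begin{itemize}
\item[(M1)] For every edge $e=[x,x']$ of $X$, the vertices $\rho(x)$ and $\rho(x')$ are joined in $Y$ by a concatenation of at most $n_e$ syllables.
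\item[(M2)] Call a $1$-chain of $Y$ {\bf relative} if its boundary is supported on $B$. The space of relative chains is spanned by $\cC$ together with an FIID family of relative chains of intensity at most $2\eps$.
\item[(M3)] $\iota(\cC)\le\delta$.
\end{itemize}
It is a {\bf model} if $\varphi$ is an immersion. Its {\bf potential} is
$$
\Pi(Y,\cC)\coloneqq\iota(E(Y))-25\,\iota(\cC)\ \ge\ -25\delta.
$$
\end{definition}

Erasing loops from a walk does not increase its number of syllables, so the walks in (M1) may be taken self-avoiding.

The graph $Y_0$ with no marked cycles is a premodel. Only (M2) needs a comment. The edges of $\Phi$ outside the forest have intensity at most $2\eps$, and each extends through the forest to a walk between vertices of $B$. These walks span the relative chains, since a relative chain supported on the forest is zero.

\begin{lemma}[\textsc{Folding}]\label{lm:fold}
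Let $(Y,\cC)$ be a premodel in which distinct marked cycles over the same cell are edge-disjoint. Then there is a model $(Y',\cC')$ with $\Pi(Y',\cC')\le\Pi(Y,\cC)$.
\end{lemma}

\begin{proof}
Identify two vertices of $Y$ if they are joined by a walk whose image in $X$ becomes trivial after canceling backtracks. Identify two edges if their endpoints have been identified. The quotient $Y'$ is connected and immersed in $X$. Let $\cC'$ be the set of images of the marked cycles. Conditions (M1) and (M3) are inherited.

Since $Y'$ is connected, its relative chains are spanned by walks between vertices of $B$. Lift such a walk to $Y$ edge by edge, and join consecutive lifts by walks as in the definition of the identification. Because $Y'\to X$ is an immersion, the joining walks become trivial in $Y'$ after canceling backtracks. Hence every relative chain of $Y'$ is the image of a relative chain of $Y$, and (M2) follows.

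Let $\cC'_j$ consist of the cycles of $\cC'$ with at least $j$ preimages in $\cC$. By edge-disjointness, each edge of $E(\cC'_j)$ has at least $j$ preimages in $Y$. Proposition~\ref{prop:overlap} gives
\begin{align*}
\iota(E(Y))-\iota(E(Y'))&\ge\sum_{j\ge2}\iota(E(\cC'_j))\\
&\ge200\sum_{j\ge2}\iota(\cC'_j)=200\big(\iota(\cC)-\iota(\cC')\big).
\end{align*}
As $\iota(\cC)\ge\iota(\cC')$, the potential does not increase.
\end{proof}

In particular, models exist. For $\eta>0$, call a model {\bf $\eta$-minimal} if its potential is within $\eta$ of the infimum over all models.

\subsection{Almost minimal models}

A model can have three kinds of defects.
\begin{itemize}
\item A {\bf leaf} is a vertex of degree one outside $B$.
\item A marked cycle is {\bf loose} if it contains an arc of $30$ edges whose interior vertices have degree two in $Y$ and lie outside $B$.
\item A {\bf gap} is a reduced walk of length $780$ in $Y$ which is mapped into the boundary of a cell, but is not contained in a marked cycle.
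\end{itemize}

\begin{proposition}[\textsc{Few cycles and few gaps}]\label{prop:minimal}
Let $0<\eta\le\eps/5$ and let $(Y,\cC)$ be an $\eta$-minimal model. Then $\iota(\cC)\le2\eps$. Moreover, there is an FIID family $\cG$ of gaps with $\iota(\cG)\le\eta$ such that every gap shares an edge with a member of $\cG$.
\end{proposition}

\begin{proof}
{\em Step 1} (Leaves). Delete all leaves and their edges. These edges are not used by marked cycles, by relative chains, or by self-avoiding walks between vertices of $B$. The result is therefore a model, and its potential is smaller by the intensity of the leaves. Hence this intensity is at most $\eta$.

\medskip
{\em Step 2} (Loose cycles). In every loose cycle $c$, choose an arc $\alpha_c$ as in the definition. Delete the edges and interior vertices of all chosen arcs, and remove the loose cycles from $\cC$. We check that the result is a model.

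A marked cycle which contains an edge of $\alpha_c$ contains all of $\alpha_c$. It then equals $c$, by Proposition~\ref{prop:SC}~(ii) and ($\star$). Thus the other marked cycles survive, and so does the complement of $\alpha_c$ in each loose cycle $c$. In particular, the graph stays connected.

Orient the loose cycles. A relative chain $z$ takes a constant value $z_c$ along $\alpha_c$. The linear map $z\mapsto z-\sum_cz_c\,c$ is a projection onto the relative chains of the new graph. It annihilates the loose cycles and fixes the other marked cycles. This gives (M2).

For (M1), take a self-avoiding concatenation of syllables between two vertices of $B$. If it uses an edge of $\alpha_c$, it traverses all of $\alpha_c$ exactly once. Some syllable contains an edge of $\alpha_c$ and lies in $c$. Indeed, a syllable with at least $7$ edges in $\alpha_c$ lies in $c$ by Proposition~\ref{prop:SC}~(ii) and ($\star$), and if there is none, then some non-trivial syllable lies inside $\alpha_c$. Enlarge this syllable so that it contains $\alpha_c$, shortening or dropping its neighbors. Then replace it by the other arc of $c$ with the same endpoints, and erase loops. The number of syllables has not increased. The new walk avoids $\alpha_c$ and uses no chosen arc which was not used before. Finitely many repetitions give (M1).

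Each loose cycle changes the potential by $-30+25=-5$. Hence the intensity of the loose cycles is at most $\eta$.

\medskip
{\em Step 3} (Marked cycles). Put $f\coloneqq\iota(\cC)$ and $r\coloneqq\iota(E(Y))-\iota(V(Y))$. Choose a spanning forest of $Y$ with exactly one vertex of $B$ in each tree, as we did for $\Phi$. The edges outside the forest have intensity $r+\eps$. Every finitely supported function on them is the restriction of a relative chain. By (M2) and Lemma~\ref{lm:dimension}, we have $r+\eps\le2\eps+f$, that is,
\begin{equation}\label{equ:rank}
r\le\eps+f.
\end{equation}

For a family $U$ of vertices of $Y$, write $\iota_U[\psi]$ for its intensity when each vertex is weighted by $\psi$. Let $U_3$ be the family of vertices of degree at least $3$. By Step~1, the vertices of degree one have intensity at most $\eps+\eta$. Since $\iota_{V(Y)}[\deg-2]=2r$, we get from~\eqref{equ:rank} that
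$$
\iota_{U_3}[\deg-2]\le2f+3\eps+\eta.
$$
Let $S\coloneqq U_3\cup B$. Using $\deg\le3(\deg-2)$ on $U_3$, we obtain
$$
\iota_S[\deg]\le3(2f+3\eps+\eta)+2\eps=6f+11\eps+3\eta.
$$

Let $\mathcal A$ be the family of marked cycles which are not loose. By Step~2, $\iota(\mathcal A)\ge f-\eta$. The vertices of $S$ cut each cycle of $\mathcal A$ into segments of fewer than $30$ edges. Each segment has two ends in $S$, and is determined by either of its two terminal half-edges. Hence $\iota(E(\mathcal A))\le15\,\iota_S[\deg]$. Proposition~\ref{prop:overlap} now gives
$$
200(f-\eta)\le90f+165\eps+45\eta.
$$
Thus $110f\le165\eps+245\eta\le214\eps$, and so $f\le2\eps$.

\medskip
{\em Step 4} (Gaps). Let $\cG$ be a maximal FIID family of pairwise edge-disjoint gaps, which exists by~\cite[Lemma~7.3]{KM04}. Suppose that $\iota(\cG)>\eta$, and choose an FIID subfamily of intensity exactly $\eta$. Close each of its gaps by a new path of $20$ edges mapped onto the rest of the boundary of the cell, and mark the resulting cycle.

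This is a premodel. Condition (M1) is inherited. Condition (M2) holds because subtracting multiples of the new cycles moves any relative chain into $Y$. Condition (M3) holds because $f+\eta\le\delta$. Distinct marked cycles over the same cell are edge-disjoint, by ($\star$) and the choice of $\cG$. The potential has changed by $(20-25)\eta=-5\eta$. Lemma~\ref{lm:fold} then produces a model which contradicts $\eta$-minimality. Hence $\iota(\cG)\le\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Gamma}}

\begin{proof}[Proof of Theorem~\ref{thm:Gamma}]
We continue under the assumption that the cost is less than $1+\eps$. For a cell $\sigma$ of $X$, define
$$
R_\sigma\coloneqq\max_{x\in V(\sigma)}\dist_X(x,\rho(x))+800\sum_{e\in E(\sigma)}n_e .
$$
This quantity is almost surely finite and does not depend on any model. Fix $R$ such that the cells with $R_\sigma>R$ have intensity at most $1/2$. Let $M$ bound the number of cells within distance $R$ of a walk of length $780$ in $X$. Fix an $\eta$-minimal model $(Y,\cC)$ with $\eta\coloneqq\min\{\eps/5,1/(2M)\}$.

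Call a cell $\sigma$ {\bf good} if no gap is mapped into the $R_\sigma$-neighborhood of $\sigma$, and {\bf bad} otherwise. By Proposition~\ref{prop:minimal}, the bad cells have intensity at most $1/2+M\eta\le1$.

For each vertex $x$ of $X$, choose a walk $q_x$ in $X$ from $x$ to $\rho(x)$. For each oriented edge $e=(x,x')$, use (M1) to choose a walk $\gamma_e$ in $Y$ from $\rho(x)$ to $\rho(x')$ of length at most $800n_e$, in such a way that reversing $e$ reverses $\gamma_e$. Since $X$ is simply connected, Proposition~\ref{prop:SC}~(iii) gives a unique $2$-chain $k_e$ with
$$
\partial k_e=e+q_{x'}-\varphi(\gamma_e)-q_x .
$$
Orient a cell $\sigma$ and concatenate the walks $\gamma_e$ along $\partial\sigma$. We obtain a closed walk $\gamma_\sigma$ in $Y$, based at $\rho(x)$ for some vertex $x$ of $\sigma$, and
\begin{equation}\label{equ:homotopy}
\partial\Big(\sigma-\sum_{e\in\partial\sigma}k_e\Big)=\varphi(\gamma_\sigma).
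\end{equation}

We claim that if $\sigma$ is good, then $\gamma_\sigma$ is a linear combination of marked cycles. Cancel its backtracks, keeping the base point. If the result has positive length, its image is a reduced closed walk in $X$. By Proposition~\ref{prop:SC}~(i), it has a subwalk of length $780$ which is mapped into the boundary of a cell. The image lies in the $R_\sigma$-neighborhood of $\sigma$, so this subwalk is not a gap. It therefore lies on a marked cycle, and we replace it by the other $20$ edges of that cycle. The new closed walk is shorter and has the same base point, so we can repeat the argument until the walk is trivial. This proves the claim.

By~\eqref{equ:homotopy} and the injectivity of $\partial$, every good cell is a linear combination of the chains $k_e$ and of cells with a marked cycle over them. Thus all $2$-chains of $X$ are spanned by three FIID families:
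\begin{itemize}
\item the chains $k_e$, one for each unoriented edge, of intensity $m+4$;
\item the cells with a marked cycle over them, of intensity at most $2\eps$;
\item the bad cells, of intensity at most $1$.
\end{itemize}
Lemma~\ref{lm:dimension} gives $16(m+1)\le m+5+2\eps$, which is false. Hence the Bernoulli action has cost at least $1+\delta/4$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:mainComplex}]
In Section~\ref{sec:complex} we showed that $\Lambda$ is a non-uniform lattice in $\aut(X)$ and that $\Gamma$ is a torsion-free hyperbolic uniform lattice. The remaining assertions are Theorem~\ref{thm:Lambda} and Theorem~\ref{thm:Gamma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainME}]
The lattices $\Lambda$ and $\Gamma$ act on $\aut(X)$ by left and right translations, so they are measure equivalent. By Theorem~\ref{thm:mainComplex}, they are finitely generated and $C^*(\Lambda)=1<C^*(\Gamma)$.
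\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainLC}]
Take $G\coloneqq\aut(X)$, which contains the lattice $\Lambda$. The proportionality of $C_*-1$ under measure equivalence gives $C_*(\Gamma)=1<C^*(\Gamma)$. So the lattice $\Gamma$ does not have fixed price, and therefore neither does $G$.
\end{proof}

\section{Future perspectives}

\begin{question}[\textsc{Quasi-isometries}]
The proof of Theorem~\ref{thm:Lambda} depends on the cusps of $\Lambda$. Is fixed price one a quasi-isometry invariant of finitely generated groups? Can two uniform lattices in the same lcsc group differ in this property?
\end{question}

\begin{question}[\textsc{Finite presentations and torsion}]
The group $\Lambda$ has finite subgroups of unbounded order. Can both groups in Theorem~\ref{thm:mainME} be taken torsion-free, or both finitely presented?
\end{question}

\appendix

\section{Additional proofs from Section~\ref{sec:Gamma}}\label{app:proofs}

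\begin{proof}[Proof of Lemma~\ref{lm:dimension}]
Discard the indices with $z_j=0$. Sort the indices $j=(g,n)$ according to $n$ and the finite set $g^{-1}\operatorname{supp}(z_j)$. Within each of these countably many classes, a support meets boundedly many others. Borel graphs of bounded degree have finite Borel colorings~\cite{KST99}. Hence $J$ splits into FIID families $J_1,J_2,\ldots$, in each of which the supports are disjoint.

Sending the basis vector of $j\in J_k$ to $2^{-k}z_j/\|z_j\|_2$ defines a bounded operator $\ell^2(J)\to\ell^2(A)$ with dense range. The partial isometry $U$ in its polar decomposition depends measurably and equivariantly on $\omega$, and $UU^*$ is the identity. Thus $\sum_j|U(a,j)|^2=1$ for all $a\in A$, while $\sum_a|U(a,j)|^2\le1$ for all $j\in J$. The Mass Transport Principle gives $\iota(A)\le\iota(J)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:entropy}]
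We follow~\cite{CHV20}. By approximation in probability, we may assume that each $\xi_\sigma$ depends on finitely many labels. Let $\tau=(\tau_g)_{g\in\Gamma}$ be further iid ${\rm Unif}[0,1]$ variables, independent of $\omega$. For a finite-valued function $\xi$ of finitely many labels, consider the conditional mutual information
$$
I_g(\xi)\coloneqq I\big(\xi;\,\omega_g\ \big|\ \tau,\,(\omega_{g'})_{\tau_{g'}<\tau_g}\big).
$$
It vanishes unless $\xi$ depends on $\omega_g$, and the chain rule gives $\sum_gI_g(\xi)=H(\xi)$. By equivariance, $I_g(\xi_\sigma)=I_1(\xi_{g^{-1}\sigma})$, and likewise for edges. Since $\Gamma$ acts freely on cells and edges, the lemma is equivalent to
$$
\sum_{\text{all }e}I_1(\xi_e)\ge400\sum_{\text{all }\sigma}I_1(\xi_\sigma).
$$
If $e$ lies on $\sigma$, then $\xi_\sigma$ is a function of $\xi_e$, so $I_1(\xi_e)\ge I_1(\xi_\sigma)$. For $s>0$, the set $A_s\coloneqq\{\sigma:I_1(\xi_\sigma)>s\}$ is finite. By Proposition~\ref{prop:SC}~(iii),
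$$
\sum_{\text{all }e}I_1(\xi_e)\ge\int_0^\infty|E(A_s)|\,ds\ge400\int_0^\infty|A_s|\,ds=400\sum_{\text{all }\sigma}I_1(\xi_\sigma). \qedhere
$$
\end{proof}

\end{document}
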